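\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Proper constant mean curvature immersions of open Riemann surfaces and their associates}
\author{Claude}
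\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We prove that every open Riemann surface $M$ has a proper conformal immersion in $\R^3$ with any given constant mean curvature $H\neq0$. In fact the projection of the immersion to a plane can be prescribed arbitrarily, up to an error of $10/|H|$ (Theorem~\ref{main}). When $M$ is not simply-connected we can also require that every cycle have zero force and zero torque, and that the associates which exist on $M$ form any given finite set (Theorem~\ref{assoc}). This answers two questions of Smyth and Tinaglia. The method also gives a Runge approximation theorem for constant mean curvature surfaces, and complete bounded examples of every bordered conformal type.
\end{abstract}

\section{Introduction.}

Which Riemann surfaces carry a complete conformal immersion of constant mean curvature in $\R^3$, and in how many ways can the induced metric then be realized? For minimal surfaces the first question is settled. Alarc\'on and L\'opez \cite{al} showed that every open Riemann surface has a conformal minimal immersion whose projection to a plane is proper, and a whole approximation theory has grown around this fact \cite{af,afl,af2}. Complete surfaces of arbitrary conformal type also exist with mean curvature one in hyperbolic space \cite{ach}. In both settings a surface is a holomorphic curve in a finite-dimensional manifold, subject to finitely many period conditions.

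For $H\ne0$ in $\R^3$ the holomorphic curve lies in a loop group \cite{dpw}, each cycle imposes infinitely many conditions, and no coordinate function is harmonic. The known examples with topology come from gluing \cite{ka} or from special choices of holomorphic data (see for instance \cite{dh,kkrs,tr}). We show here that there is nevertheless no restriction on the conformal type, and on scales larger than $1/|H|$ there is none on two of the three coordinates. Write $\pi\colon\R^3\to\R^2$ for the projection along the $x_3$-axis.

\begin{theorem}\label{main}
Let $M$ be an open Riemann surface, let $H\neq0$, and let $f\colon M\to\R^2$ be any continuous map. There is a complete conformal immersion $x\colon M\to\R^3$ with constant mean curvature $H$ such that
$$|\pi\circ x-f|\le \frac{10}{|H|}.$$
In particular $M$ has a proper conformal immersion with constant mean curvature $H$, and also a complete one inside a solid cylinder.
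\end{theorem}

The last sentence follows on taking $f$ proper or constant. Nothing like the estimate can hold for minimal surfaces, where $\pi\circ x$ is harmonic, and the constant $10$ cannot be replaced by one smaller than $\frac12$ (Remark~\ref{sharp}).

The second question was studied by Smyth and Tinaglia \cite{st}. The isometric immersions of $M$ with the same constant mean curvature as $x$ are, up to congruence, those associates $x_t$, $t\in\R/2\pi\Z$, which descend from the universal cover to $M$. They proved that either all associates descend or only finitely many do, and that in the first case the force and torque of every cycle vanish. They asked whether surfaces with topology can satisfy these vanishing conditions, and whether the conditions produce a deformation. Even among proper surfaces of a fixed conformal type, the answers are yes and no.

\begin{theorem}\label{assoc}
Suppose that $M$ is not simply-connected, and let $S\subset\R/2\pi\Z$ be a finite set containing $0$. The immersion in Theorem~\ref{main} can be chosen so that every cycle has zero force and zero torque, and $x_t$ descends to $M$ if and only if $t\in S$. The induced metric then has exactly $|S|$ congruence classes of isometric immersions with mean curvature $H$.
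\end{theorem}

Thus the finite alternative in \cite{st} admits no refinement. Embedded surfaces behave differently: Meeks and Tinaglia \cite{mt} proved rigidity for large classes of them. We make no claim about embeddedness or about compact surfaces, and we do not control the coordinate $x_3$ in Theorem~\ref{main}.

The plan of the proof is borrowed from minimal surfaces. One approximates on an exhaustion and corrects the periods as in \cite{al,af}, and one moves the boundary by a Riemann--Hilbert deformation as in \cite{adfl}. We solve the period problem by an implicit function theorem in a Wiener algebra, following Traizet \cite{tr}. What is missing for $H\ne0$ is the main device of \cite{al}, that of keeping one coordinate fixed during the approximation. Its place is taken by Lemma~\ref{cylinder}, which extends a surface over a disk of given conformal shape by wrapping the disk very rapidly around a cylinder. The estimate behind it treats the Iwasawa decomposition as a Riemann--Hilbert problem, an idea used by Bobenko and Its \cite{bi} for the Smyth surfaces.

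\section{The associate family and its potentials}\label{potentials}

Multiplying $x$ and $f$ by $H$, we assume from now on that $H=1$. Identify $\R^3$ with $\mathfrak{su}(2)$, where $|X|^2=-2\tr X^2$ and $X\times Y=-[X,Y]$. Put $\g=\mathfrak{sl}(2,\C)$ and, for $v\in\C^2$,
$$E_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad E_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad \sigma=E_++E_-,\quad
\nu(v)=\begin{pmatrix}-v_1v_2&v_1^2\\-v_2^2&v_1v_2\end{pmatrix}.$$
We take $\R i\sigma$ as the $x_3$-axis. The matrices $\nu(v)$ are exactly the nilpotent ones, $\nu(e_1)=E_+$, and $\nu(gv)=g\nu(v)g^{-1}$ for $g\in SL(2,\C)$.

Let $\Lambda$ be the Banach Lie group of $SL(2,\C)$-valued Laurent series $\sum a_n\la^n$ with $\sum 2^{|n|}|a_n|<\infty$. Let $\Lambda^+$ be the subgroup of {\it positive} loops, those without negative powers. Their Lie algebras are $\Lambda\g$ and $\Lambda^+\g$. On the unit circle we write $\la=e^{it}$. Let $\Omega\subset\Lambda$ consist of the loops which are unitary on the circle and equal to $I$ at $\la=1$, and put $\Phi^*(\la)=\Phi(1/\bar\la)^*$. The Iwasawa decomposition says that multiplication $\Omega\times\Lambda^+\to\Lambda$ is a diffeomorphism \cite{ps,dpw,tr}. For $\Phi=FB$ so decomposed, put
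$$\Sym\Phi=\partial_tF\,F^{-1}\big|_{t=0}\in\R^3 .$$
This is unchanged if $\Phi$ is multiplied on the right by a positive loop, and $\Sym(F_0\Phi)=\Sym F_0+\Sym\Phi$ for $F_0\in\Omega$.

We recall the representation of Dorfmeister, Pedit and Wu \cite{dpw}. Fix a holomorphic 1-form $\theta$ on $M$ without zeros. Let $\Phi=FB$ be a holomorphic map from the universal cover of a domain in $M$ to $\Lambda$. Suppose that its {\it potential} $\xi=\Phi^{-1}d\Phi$ is single-valued and equals $\la^{-1}\nu(v)\theta$ plus a positive term, with $v$ holomorphic. Then
\begin{equation}\label{mc}
F^{-1}dF=(\la^{-1}-1)a+(1-\la)a^*,\qquad a=\nu(B(0)v)\,\theta ,
\end{equation}
and $x=\Sym\Phi$ satisfies $dx=-i(a+a^*)$. Since $a$ is nilpotent, $x$ is conformal, and the integrability of \eqref{mc} says that it has mean curvature one. It is branched only at the zeros of $v$. Its associates are $x_t=\partial_tF\,F^{-1}$. A {\it gauge} is a single-valued holomorphic map $G$ into $\Lambda^+$; replacing $\Phi$ by $\Phi G$ does not change $F$. Near a point where $v\neq0$ there are a gauge and a coordinate $z$ with
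\begin{equation}\label{normal}
\xi=(\la^{-1}E_++\xi_0+\la\xi_1+\cdots)\,dz,
\end{equation}
and the Hopf differential is then a constant multiple of $q\,dz^2$, where $q=(\xi_0)_{21}$.

Along a closed curve $\gamma$, $\Phi$ is multiplied on the left by its monodromy $m_\gamma$. If $m_\gamma\in\Omega$ then $B$ is unchanged and
\begin{equation}\label{period}
x_t\circ\gamma=m_\gamma x_tm_\gamma^{-1}+\partial_tm_\gamma\,m_\gamma^{-1}.
\end{equation}
Fix the finite set $S\ni0$ and an integer $k\ge1$, and put
$$p(\la)=\prod_{\tau\in S}(\la-e^{i\tau})^{2k},\qquad \G=\{m\in\Omega: p \text{ divides } m-I\}.$$
This is a closed normal subgroup of finite codimension in $\Omega$. For a unit vector $X\in\R^3$ it contains $m_*=\exp\big(X\prod_{\tau\in S}\sin^{2k}\frac{t-\tau}2\big)$.

\begin{lemma}\label{periods}
Suppose that $x$ is an immersion and all its monodromies lie in $\G$. Then $x_t$ descends for each $t\in S$. If $k\ge2$, every cycle has zero force and torque. If some $m_\gamma$ is close enough to $m_*$, no other associate descends.
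\end{lemma}

\begin{proof}
The first statement follows from \eqref{period}. If $k\geq2$, the motions in \eqref{period} are the identity up to $O(t^3)$, and this survives composing $x_t$ with a smooth family of motions. So for the normalized family of \cite{st} the derivatives $x'$ and $x''$ at $t=0$ are single-valued. By \cite[Lemma 3.2 and proof of Lemma 4.1]{st}, the force form is $-dx'$ and three times the torque form is $d(x''+x'\times x+x)$. Both are therefore exact.

Finally, if $x_t$ descends then $m_\gamma(e^{it})=\pm I$. On the circle neither $(m_*-I)/p$ nor $m_*+I$ is ever the zero matrix, and this is an open condition in $\G$.
\end{proof}

We write $\equiv$ for congruence modulo $(\la-1)^2$. Let $\Lambda_*$ be the group of loops $\Phi\equiv I$, and let $\Lambda_*^+=\Lambda_*\cap\Lambda^+$. The homotopy $G(1+\tau(\la-1))$, $0\le\tau\le1$, shows that $\Lambda^+_*$ is connected. If the monodromies lie in $\Lambda_*$, we can arrange $\Phi\equiv I$ by the gauge
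\begin{equation}\label{regauge}
G=\Phi(1)^{-1}\exp\big((1-\la)\,\partial_\la\Phi(1)\,\Phi(1)^{-1}\big).
\end{equation}
The potential then takes the form
\begin{equation}\label{potential}
\xi=(1-\la)^2\big(\la^{-1}\nu(v)+\eta\big)\theta,\qquad v\in\C^2,\quad \eta\in\Lambda^+\g .
\end{equation}
Moreover $B\equiv F^{-1}$, and so
\begin{equation}\label{Btilde}
B=\exp(i(\la-1)x)\,\widetilde B,\qquad \widetilde B\in\Lambda^+_* .
\end{equation}

Fix a closed disk $D_0\subset M$ and a base point in it.

\begin{definition}{\rm
A compact connected set $K\supset D_0$ is {\it admissible} if it is a subcomplex of a piecewise smooth triangulation of $M$ and no component of $M\setminus K$ is relatively compact. A {\it frame on $K$} is a multivalued holomorphic map $\Phi$ into $\Lambda_*$, defined near $K$, such that its potential has the form \eqref{potential}, its monodromies along curves in $K$ lie in $\G$, and $x$ has an unbranched isolated umbilic inside $D_0$. The frame is {\it global} if $v$ and $\eta$ are holomorphic on all of $M$ and $v$ has no zeros.}
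\end{definition}

To {\it approximate} $\Phi$ on a compact set is to approximate there $F$ and any given finite number of its derivatives. This approximates $x$ and the monodromies, and the umbilic persists by Hurwitz's theorem. A new frame and its surface will be denoted by $\Phi^\sharp$ and $x^\sharp$.

We shall use the Runge--Mergelyan theorem in the following form \cite{bis}. If a compact set in $M$ has no relatively compact complementary component, then every function continuous on it and holomorphic in its interior is a uniform limit of functions holomorphic on $M$. Truncating in $\la$, the same holds for functions with values in $\Lambda^+\g$.

\section{Closing the periods}\label{closing}

The umbilic is needed for the following reason.

\begin{lemma}\label{dense}
Let $\Phi$ be a frame and $J$ an arc in its domain. The spaces $\Ad\Phi(z)\Lambda^+\g$, $z\in J$, span a dense subspace of $\Lambda\g$.
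\end{lemma}

\begin{proof}
Let $\ell$ be a continuous complex linear functional which vanishes on these spaces. By analytic continuation it does so for every $z$, so we may work near the umbilic, in the gauge \eqref{normal}. Write $\ell(\Ad\Phi(z)X)=\sum_n\tr(Y_n(z)X_{-n})$. Then $Y=\sum Y_n\la^n$ is a formal series with only positive powers, and $dY=[Y,\xi]$.

Suppose $Y\neq0$, and let $Y_j$ be its first coefficient which is not identically zero. The terms in $\la^{j-1}$ give $[Y_j,E_+]=0$, so $Y_j=cE_+$. The diagonal terms in $\la^j$ give $(Y_{j+1})_{21}=cq$. The series $\tr Y^2$ does not depend on $z$, and its coefficient of $\la^{2j+1}$ is $2c^2q$. As $q$ has an isolated zero, $c$ vanishes identically, a contradiction. Hence $\ell=0$.
\end{proof}

Let $\Sigma\subset M$ be a finite connected graph through the base point, with no relatively compact complementary component. A maximal tree determines generators $\gamma_1,\dots,\gamma_r$ of $\pi_1(\Sigma)$, each containing one edge which lies on none of the others. All solutions below have the same value at the base point, and that value lies in $\Lambda_*$.

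\begin{lemma}\label{close}
Let $\xi$ be a bounded piecewise continuous form \eqref{potential} along $\Sigma$ with monodromies in $\G$. Suppose that on some arc of each edge outside the tree $\xi$ is the potential of a frame. Let $\xi_N$ be $\Lambda\g$-valued forms with monodromies in $\Lambda_*$, converging to $\xi$ in $L^1(\Sigma)$. Then for large $N$ there are holomorphic maps $\eta_N\colon M\to\Lambda^+\g$, tending to zero locally uniformly, such that the monodromies of $\xi_N+(1-\la)^2\eta_N\theta$ lie in $\G$.
\end{lemma}

\begin{proof}
A variation $\delta\xi$ produces $\delta m_\gamma\,m_\gamma^{-1}=\int_\gamma\Ad\Phi\,\delta\xi$. We have $(1-\la)^2=\la(2\cos t-2)$. The Lie algebras of $\Lambda_*$ and $\G$ are $(2\cos t-2)\Lambda\g$ and $(2\cos t-2)\mathfrak u$, where $\mathfrak u$ is closed and of finite codimension in the space of skew-Hermitian loops.

For a single point $z$ we have $\la\Ad\Phi(z)\Lambda^+\g=\Ad F(z)(\la\Lambda^+\g)$. Its sum with the skew-Hermitian loops is direct, closed and of real codimension three. Hence its sum with $\mathfrak u$ is closed and of finite codimension. By Lemma~\ref{dense} there are finitely many points $z_{ij}$ on the given arc of $\gamma_i$ with
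$$\mathfrak u+\sum_j\la\Ad\Phi(z_{ij})\Lambda^+\g=\Lambda\g .$$
By Mergelyan's theorem, choose holomorphic 1-forms $\omega_{ij}$ on $M$ which on $\Sigma$ are close to forms of integral one supported very near $z_{ij}$. For $X_{ij}\in\Lambda^+\g$ and $g_i\in\G$ consider the map
$$(X,g)\longmapsto\Big(m_{\gamma_i}\big(\xi+(1-\la)^2\textstyle\sum X_{lj}\omega_{lj}\big)\,g_i^{-1}\Big)_{i=1}^r\in\Lambda_*^r .$$
At $X=0$, $g_i=m_{\gamma_i}(\xi)$ its value is the identity. Its derivative there is close in norm to a fixed surjective operator, and so is surjective. The same maps formed with $\xi_N$ converge to it in $C^1$ near this point. By Graves' theorem \cite{gr} they take the identity as a value, at points where $X\to0$.
\end{proof}

\begin{lemma}\label{runge}
Every frame on an admissible set $K$ can be approximated on $K$ by global frames on $K$.
\end{lemma}

\begin{proof}
Approximate $v$ and $\eta$ on a regular neighborhood of $K$ by maps holomorphic on $M$. The image of $v$ has measure zero in $\C^2$, so adding a generic small constant removes its zeros. Potentials of the form \eqref{potential} have monodromy in $\Lambda_*$, so Lemma~\ref{close} applies, with $\Sigma$ a graph onto which $K$ retracts by deformation.
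\end{proof}

\begin{lemma}\label{edge}
Let $\Phi$ be a global frame on $K$. Let $e$ be an arc which meets $K$ in one or both of its endpoints, with $K\cup e$ admissible, and let $c\colon e\to\R^3$ be continuous and equal to $x$ on $e\cap K$. Then $\Phi$ can be approximated on $K$ by global frames on $K\cup e$ for which $x^\sharp$ is uniformly close to $c$ on $e$. If both endpoints lie in $K$, the monodromy along a given curve passing once through $e$ can be made close to any given element of $\G$.
\end{lemma}

\begin{proof}
Call a path in $\Omega$ {\it horizontal} if it is made of finitely many translates of one-parameter groups with generators $(\la^{-1}-1)a+(1-\la)a^*$, $a$ nilpotent. These generators span the space of loops $(\cos t-1)X+(\sin t)Y$ with $X,Y\in\mathfrak{su}(2)$. They therefore generate the Lie algebra of all $\mathfrak{su}(2)$-valued trigonometric polynomials vanishing at $t=0$, which is dense in the Lie algebra of $\Omega$. By the product formulas for $\exp(X+Y)$ and $\exp[X,Y]$, every continuous path in $\Omega$ is a uniform limit of horizontal paths with the same initial point. By Chow's theorem in the finite-dimensional group $\Omega/\G$, a short horizontal correction makes the final points agree modulo $\G$.

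Keep $\Phi$ on a small regular neighborhood $K'$ of $K$, and change $c$ slightly so that $c=x$ on $e\cap K'$. Along the rest of $e$ choose a path $\widetilde F$ in the connected group $\Omega$ which starts at the value of $F$. If $e$ returns to $K$, let it end at the value of $F$ there, multiplied on the left by the element of $\G$ which gives the desired monodromy. Multiplying $\widetilde F$ by $\exp(\sin t\,(c-\Sym\widetilde F))$ arranges $\Sym\widetilde F=c$. Replace it by a nearby horizontal path $F$, with the same end modulo $\G$. Continue $B$ along $e$ by \eqref{Btilde}, using a smooth path $\widetilde B$ in $\Lambda^+_*$ with the required end values.

Then $\Phi=FB\equiv I$ along $e$, its potential has the form \eqref{potential} with $v$ and $\eta$ piecewise continuous, and all monodromies lie in $\G$. By Mergelyan's theorem we approximate $v$ and $\eta$ by maps holomorphic on $M$, uniformly on $K'$ and boundedly in $L^2$ on $e$. We finish as in Lemma~\ref{runge}.
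\end{proof}

\section{Moving the boundary with spheres}\label{spheres}

Both of our deformations add to the potential a term which is negligible on one side of a curve and large on the other. Up to the curve, its effect is easily computed.

\begin{lemma}\label{layer}
Let $\Phi$, with potential $\xi$, and $W\in\Lambda\g$ be holomorphic near a rectangle $-\delta\le\Re h\le0$, $|\Im h|\le b$. Suppose that
$$\Phi_N^{-1}d\Phi_N=\xi+W\,d(e^{Nh})+\ve_N,$$
that the $L^1$ norm of $\ve_N$ on horizontal segments tends to zero uniformly, and that $\Phi_N\to\Phi$ uniformly on the left side. Then $\Phi_N=\Phi\exp(e^{Nh}W)+o(1)$ uniformly on the rectangle.
\end{lemma}

\begin{proof}
The map $Y=\Phi_N\Phi^{-1}$ satisfies $Y^{-1}dY=(\Ad\Phi\,W)\,d(e^{Nh})+\Ad\Phi\,\ve_N$. Along the horizontal segment ending at $h$ the right-hand side is bounded in $L^1$. Replacing $\Ad\Phi\,W$ by its value at $h$ changes it by $O(1/N)$ in $L^1$. Gronwall's inequality gives the result.
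\end{proof}

The unitary factor of $I+\tau\la^{-1}E_+$ is, up to a constant on the right,
$$\frac1{\sqrt{1+|\tau|^2}}\begin{pmatrix}1&\tau/\la\\-\bar\tau\la&1\end{pmatrix},\quad\text{so}\quad
\Sym(I+\tau\la^{-1}E_+)=\frac{-i}{1+|\tau|^2}\begin{pmatrix}|\tau|^2&\tau\\ \bar\tau&-|\tau|^2\end{pmatrix}.$$
This is a unit sphere through the origin. Conjugating by $SU(2)$, we find for each unit vector $n$ a line in $\C^2$, depending continuously on $n$, with the following property. For $w$ in this line, $\Sym(I+\tau\la^{-1}\nu(w))$ lies on the unit sphere with center $n$, and it tends to $2n$ as $|\tau||w|^2\to\infty$.

\begin{lemma}\label{steer}
Let $\Phi$ be a frame on an admissible domain $D$ with real analytic boundary, let $c\colon\partial D\to\R^3$ be continuous, and let $\ve>0$. On any compact subset of the interior of $D$, $\Phi$ can be approximated by global frames on $D$ such that $|x^\sharp-c|<\ve$ on $\partial D$, and each $z\in D$ satisfies one of the following:
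\begin{itemize}
\item[(i)] $|x^\sharp(z)-x(z)|<\ve$;
\item[(ii)] $x^\sharp(z)$ is within $2+\ve$ of the segment $[x(\zeta),c(\zeta)]$, for some $\zeta\in\partial D$ within $\ve$ of $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $n$ be a continuous field of unit vectors on $\partial D$. We first show that the boundary values can be moved close to $x+2n$, in such a way that each $x^\sharp(z)$ is close either to $x(z)$, or to the unit sphere with center $x(\zeta)+n(\zeta)$ for a boundary point $\zeta$ near $z$.

Each boundary curve has a collar with a coordinate $\zeta=e^h$ in which the curve is $|\zeta|=1$ and $D$ lies in $|\zeta|\le1$. Along the curve choose a continuous $w$ in the line belonging to $n$, with $|w|$ large. Choose a Laurent polynomial $u$ in $\zeta$, with values in positive $\C^2$-valued loops, which is uniformly close to $B^{-1}w$ on the curve. Let $u_0$ be its value at $\la=0$. Define $s$ by $s^2\theta=d(\zeta^N)$, taking on each collar the parity of $N$ which makes $s$ single-valued. Let $\chi$ be a cutoff supported in the collar and equal to one near the curve. The maps
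$$v+\chi su_0,\qquad \eta+\chi s^2\la^{-1}\big(\nu(u)-\nu(u_0)\big)$$
fail to be holomorphic only where $d\chi\ne0$, and there $s$ is exponentially small in $N$. Solving a $\bar\partial$-equation makes them holomorphic near $D$ with an exponentially small change. The resulting potentials converge to $\xi$ inside $D$, so Lemma~\ref{close} corrects their monodromy. We obtain frames $\Phi_N$ on $D$.

Since $|s|$ has integral $O(N^{-1/2})$ along radial segments, Lemma~\ref{layer} applies with $W=\la^{-1}(1-\la)^2\nu(u)$. Where $\zeta^N$ is small, $\Phi_N$ is close to $\Phi$. Elsewhere $|\zeta|=1-O(1/N)$ and, with $F$, $B$, $w$ evaluated at $\zeta/|\zeta|$, $\Phi_N$ is close to
$$F\exp\big(\zeta^N\la^{-1}(1-\la)^2\nu(w)\big)B\ \in\ F\,\big(I+\zeta^N\la^{-1}\nu(w)\big)\,\Lambda^+ .$$
Applying $\Sym$, and then Lemma~\ref{runge}, proves our first assertion.

Now perturb $c$ so that $c-x$ has no zeros, and divide it into equal parts $d$ with $|d|<4$. Choose a continuous unit field $y\perp d$ and put $n_\pm=d/4\pm(1-|d|^2/16)^{1/2}y$. These are unit vectors with $2n_++2n_-=d$. Apply the first assertion alternately with $n_+$ and $n_-$, with small errors and in ever thinner collars. Up to these errors, each of the unit spheres used passes through a point of $[x(\zeta),c(\zeta)]$. This gives (ii).
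\end{proof}

\section{Extension along a cylinder}\label{extension}

The constant potential $A\,d\varphi$, where
$$A=\la^{-1}E_++E_-,$$
produces a vertical cylinder. We need to recognize loops which stay near it when $\varphi$ is huge. Put $\la=\mu^2$ and, for any loop $X$,
$$\widehat X(\mu)=\begin{pmatrix}\mu^{1/2}&0\\0&\mu^{-1/2}\end{pmatrix}X(\mu^2)\begin{pmatrix}\mu^{-1/2}&0\\0&\mu^{1/2}\end{pmatrix}.$$
Then $\widehat A=\sigma/\mu$. If $X$ is positive and $X(0)$ is upper triangular, $\widehat X$ is holomorphic for $|\mu|<\sqrt2$. For $\Theta\in\C$ put
$$F_\Theta=\exp\big((\Theta/\mu-\bar\Theta\mu)\sigma\big),\qquad U_\pm=\{0<|\mu|\le1:\pm\Re(\Theta/\mu)\ge0\}.$$
When $\Theta=0$, take any two complementary half-disks as $U_\pm$. Note that $F_\Theta$ is unitary both on the unit circle and on the diameter $U_+\cap U_-$.

\begin{lemma}\label{rh}
There is an absolute constant $\ve_0>0$ with the following property. Let $\Phi\in\Lambda$ and $\alpha,\Theta\in\C$. Suppose that $\widehat\Phi=LF_\alpha C_\pm F_\Theta B_\pm$ in $U_\pm$ near the unit circle, where
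\begin{itemize}
\item[(i)] $L$ is holomorphic near the circle, $L=I+O(|\mu-1|^2)$, and $|L^*L-I|\le\ve_0|\mu-1|^2$ on the circle;
\item[(ii)] $C_\pm$ and $B_\pm$ are continuous on $U_\pm$ and holomorphic inside, $B_\pm$ and $B_\pm^{-1}$ are bounded, and $|C_\pm-I|\le\ve_0|\mu-1|^2$;
\item[(iii)] $C_+F_\Theta B_+=C_-F_\Theta B_-$ on the diameter.
\end{itemize}
Then $|\pi\Sym\Phi|<2$.
\end{lemma}

\begin{proof}
Write $\Phi=FB$ with $F$ unitary and $B(0)$ upper triangular; this changes our usual factors only by a constant unitary matrix. Put $Y=\widehat BB_\pm^{-1}$ on $U_\pm$, and extend it outside the disk by $Y(\mu)=Y(1/\bar\mu)^{*-1}$. Near the circle
\begin{equation}\label{Fhat}
\widehat F=LF_\alpha C_\pm F_\Theta Y^{-1}.
\end{equation}
The matrix $Y$ is bounded, invertible and holomorphic off the union $\Gamma$ of two orthogonal great circles of the Riemann sphere. Across $\Gamma$ its boundary values satisfy $Y_+=Y_-V$. On the diameter $V=F_\Theta^{-1}C_-^{-1}C_+F_\Theta$ by (iii), and the jump outside the disk is obtained from this by reflection. On the unit circle, since $\widehat F$ is unitary, $V=(LF_\alpha C_\pm F_\Theta)^*(LF_\alpha C_\pm F_\Theta)$.

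Rotate the sphere so that, in the new coordinate $\omega$, $\Gamma$ is a fixed bounded pair of circles. Let $\omega_1$ be the point $\mu=1$. In all cases $|V-I|\le C\ve_0|\omega-\omega_1|^2$, with $C$ absolute. The matrix $Z=Y(\omega=\infty)^{-1}Y$ satisfies
$$Z(\omega)=I+\frac1{2\pi i}\int_\Gamma\frac{Z_-(V-I)}{\omega'-\omega}\,d\omega' .$$
The Cauchy operator is bounded on $L^2(\Gamma)$, so for small $\ve_0$ we get $\|Z_-\|_{L^2}\le C$; this is the usual small-norm estimate \cite{bc}. Because $V-I$ vanishes to second order at $\omega_1$, dominated convergence gives
$$Z=Z_1+(\omega-\omega_1)Z_2+o(|\omega-\omega_1|),\qquad |Z_1-I|+|Z_2|\le C\ve_0,$$
along any segment which ends at $\omega_1$ and is transverse to $\Gamma$ there. Take such a segment in $U_+$ or $U_-$ and differentiate \eqref{Fhat} along it. The factors $L$ and $C_\pm$ do not contribute, and $F_{\alpha+\Theta}(1)$ is unitary. Hence at $t=0$ the vector $\partial_t\widehat F\,\widehat F^{-1}$ is within $C\ve_0$ of $\partial_tF_{\alpha+\Theta}\,F_{\alpha+\Theta}^{-1}$, which is vertical. Finally $\partial_t\widehat F\,\widehat F^{-1}=\Sym\Phi+y-F(1)yF(1)^{-1}$, where $y=\operatorname{diag}(i/4,-i/4)$ has length $\frac12$. So $|\pi\Sym\Phi|\le1+C\ve_0$.
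\end{proof}

Let $K$ and $K\cup\Delta$ be admissible, where $\Delta$ is a triangle which meets $K$ in exactly two of its sides. Let $D$ be a thin regular neighborhood of $K$ with real analytic boundary, so that $\Delta\cap\partial D$ is an arc cutting off a disk from $\Delta$.

\begin{lemma}\label{cylinder}
There is an absolute constant $\ve_1>0$ with the following property. Let $\Phi$ be a global frame on $D$, and suppose that $|x-P|<\ve_1$ on $\Delta\cap\partial D$ for some point $P\in\R^3$. Given $\ve>0$, $\Phi$ can be approximated on $K$ by global frames on $K\cup\Delta$ such that each $z\in\Delta$ satisfies one of the following:
\begin{itemize}
\item[(i)] $z\in D$ and $|x^\sharp(z)-x(z)|<\ve$;
\item[(ii)] $|\pi x^\sharp(z)-\pi P|<2$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiplying on the left by an element of $\Omega$ and using \eqref{regauge}, we may assume $P=0$. This is undone at the end.

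Attach to $D$, along a slightly longer boundary arc $J$ on which $|x|<\ve_1$, a Jordan domain slightly larger than $\Delta\setminus D$. Map it conformally onto a rectangle so that $J$ becomes the left side, lying in $\Re h=0$. By reflection the coordinate $h$ extends across the interior of $J$. Choose a slightly shorter and narrower rectangle, and prolong it a little way into $D$. This gives an open rectangle
$$Q=\{-\delta<\Re h<b_1,\ |\Im h|<b_2\}$$
which contains $\Delta\setminus D$, and whose closure misses $K$. We may assume that its horizontal sides miss $\Delta$. Let $O$ be the union of $Q$ and the interior of $D$, with these two sides removed. It is a neighborhood of $K\cup\Delta$ with the homotopy type of $K$.

{\it The gauge.} On $J$, the map $\widetilde B^{-1}$ of \eqref{Btilde} is a path in the connected group $\Lambda^+_*$, and so is a finite product of exponentials of paths in its Lie algebra. By Mergelyan's theorem it is uniformly approximated by gauges $M\to\Lambda^+_*$. After such a gauge $\Phi$ is close to $F\exp(i(\la-1)x)$ on $J$. Therefore, for some $\delta_1>0$ and an absolute constant $C$,
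\begin{equation}\label{almost}
\|\Phi^*\Phi-I\|\le C\ve_1\quad\text{on } Q\cap\{|\Re h|\le\delta_1\}.
\end{equation}

{\it The new potential.} On $Q$ multiply $(N\,dh/\theta)^{1/2}e^{Nh/2}$ by a function of $\Re h$ which is $0$ near $-\delta$ and $1$ for $\Re h\ge-\delta/2$, and extend by zero to $O$. Solving a $\bar\partial$-equation, we make this into a holomorphic function $s$ on $O$ with a change which is exponentially small in $N$. Choose holomorphic 1-forms $\beta_N\to0$ on $M$ such that $s^2\theta+\beta_N=d\varphi$ is exact on $O$, with $\varphi=0$ at the base point. Put
$$X=\begin{pmatrix}v_1&0\\v_2&-v_1\end{pmatrix},\qquad
\xi_N=\xi+\big(s^2A+s(1-\la)^2[X,A]\big)\theta+\la(2-\la)A\beta_N .$$
The coefficient of $\la^{-1}$ is $\big(\nu(v)+s[X,E_+]+s^2E_+\big)\theta=\nu(v+se_1)\theta$. Also $\xi_N\equiv A\,d\varphi$, so the monodromies lie in $\Lambda_*$, and $\xi_N\to\xi$ near $K$. By Lemma~\ref{close} we may add to $\xi_N$ a term $(1-\la)^2\eta_N\theta$, with $\eta_N\to0$, after which the monodromies lie in $\G$. The solution $\Phi_N$ satisfies $\Phi_N\equiv e^{\varphi A}$. The gauge \eqref{regauge} turns it into a frame, to which Lemma~\ref{runge} applies. It remains to locate $\Sym\Phi_N$ on $\Delta$.

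Outside $Q\cap\{\Re h>-\delta_1\}$ we have $\Phi_N\to\Phi$, which gives (i). For $-\delta_1\le\Re h\le0$ we have $\varphi=e^{Nh}+o(1)$, so Lemma~\ref{layer} gives
\begin{equation}\label{start}
\Phi_Ne^{-\varphi A}=\Phi+o(1).
\end{equation}
The left-hand side is $\equiv I$. Division by $(\la-1)^2$ is a bounded operation on loops divisible by it, so by \eqref{almost} its transform $L$ satisfies (i) of Lemma~\ref{rh}, if $\ve_1$ is small and $N$ is large. That lemma, with $\alpha=\varphi$, $\Theta=0$, $C_\pm=I$ and $B_\pm=e^{\bar\alpha\mu\sigma}$, gives (ii). We are left with $\Re h>0$.

{\it A normal form.} Absorb $(\theta/dh)^{1/2}$ into $v$ and $s$. Then $s=\sqrt Ne^{Nh/2}+o(1)$ and
$$\xi_N=\big(s^2A+s(1-\la)^2[X,A]+O(1)\big)dh .$$
Here and below the bounds are in the norm of $\Lambda\g$. They are uniform in $N$, on the part of any compact subset of $Q$ where $\Re h\ge-\mathrm{const}/N$. By Cauchy's estimate, differentiation in $h$ costs a factor $O(N)$. Put $\rho=1+N/|s|$. Since $N/|s|^2=O(1)$, we have $\rho=O(\sqrt N)$ and $\rho/|s|^2=O(N^{-1/2})$.

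Let $g\in SL(2,\C)$ be lower triangular with $ge_1=e_1+v/s$, so that $\log g=X/s+O(|s|^{-2})$. Apply the gauge $G_1=\exp((1-\la)^2\log g)$. It cancels the term $s(1-\la)^2[X,A]$ up to $O(1)$, it makes the coefficient of $\la^{-1}$ exactly $s^2E_+$, and $G_1^{-1}\partial_hG_1=O(N/|s|)$. The potential is now $(s^2A+R_1)\,dh$, with $R_1$ positive and $O(\rho)$.

Next let $r=R_1(0)_{21}$, define the small function $\kappa$ by $e^{-4\kappa}=1+r/s^2$, and apply the gauge $G_2=\exp\big((1-\la)^2\operatorname{diag}(\kappa,-\kappa)\big)$. Here $G_2^{-1}\partial_hG_2=O(N\rho/|s|^2)=O(\rho)$. The potential becomes
$$(uA+R)\,dh,\qquad u=s^2(1+r/s^2)^{1/2},$$
where $R$ is positive, $R(0)$ is upper triangular and $R=O(\rho)$. As $G_1\equiv G_2\equiv I$, the loop $R$ is congruent to a scalar multiple of $A$.

Write $\widehat R=d\,\sigma+R'$, where $d$ is a scalar and $R'$ anticommutes with $\sigma$. Both are holomorphic for $|\mu|<\sqrt2$, and on the closed unit disk $d=O(\rho)$ and $R'=O(\rho|\mu-1|^2)$. Multiply on the right by $G_3=\exp(-\mu\sigma R'/2u)$. This removes $R'$ and leaves
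\begin{equation}\label{reduced}
\big((u/\mu+d)\sigma+\widetilde R\big)dh,\qquad \widetilde R=O\big(|\mu-1|^2N\rho/|s|^2\big)\quad\text{for }|\mu|\le1.
\end{equation}
Each $G_j$ is $I+O(N^{-1/2})$, and $G_3-I=O(N^{-1/2}|\mu-1|^2)$.

{\it Integration.} Fix a point $h$ of $\Delta$ with $\Re h>0$, and put $h_*=i\Im h$. In the variable $w=e^{Nh}$ these two points lie on a ray from the origin, and $u\,dh=(1+O(N^{-1/2}))\,dw$. So a primitive of $u\,dh$ is injective, and nearly a translation, on a convex neighborhood of the segment joining them in a sector about this ray. Hence $h_*$ is joined to $h$ by a path along which $u\,dh$ has constant argument and whose direction in the $w$-plane is within $o(1)$ of the ray. Let $\Theta=\int u\,dh$ along this path. On it $|dh|=|dw|/N|w|$ and $|s|^2$ is comparable to $N|w|$, so
$$\int|d|\,|dh|=O(1),\qquad \int|\widetilde R|\,|dh|=O(N^{-1/2}|\mu-1|^2).$$

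For $\mu\in U_\pm$ the sign of $\Re(u\,dh/\mu)$ is constant along the path, and Levinson's method applies. Work in a unitary eigenbasis of $\sigma$ and seek a solution of \eqref{reduced} in the form $\exp\big(\sigma\int(u/\mu+d)\,dh\big)(I+Z_\pm)$. Integrate the equations for the diagonal entries of $Z_\pm$ from $h_*$. Integrate the equation for each off-diagonal entry from the end of the path for which its exponential kernel is bounded by $\exp(2\int|d||dh|)$. The resulting integral equation is a contraction. Its solution is $O(N^{-1/2}|\mu-1|^2)$, continuous on $U_\pm$ and holomorphic inside. The solution of \eqref{reduced} which equals $I$ at $h_*$ therefore has, at $h$, the value
$$(I+Z_\pm(h_*))^{-1}\,e^{\Theta\sigma/\mu}\,e^{\sigma\int d\,dh}\,(I+Z_\pm(h)).$$

Put $\Psi=\Phi_NG_1G_2$ and $\alpha=\varphi(h_*)=O(1)$, and let $L$ be the transform of $\Psi(h_*)e^{-\alpha A}$. By \eqref{almost} and \eqref{start}, $L$ again satisfies (i) of Lemma~\ref{rh}. Using $e^{\Theta\sigma/\mu}=F_\Theta e^{\bar\Theta\mu\sigma}$ and the same identity for $\alpha$, we obtain $\widehat\Psi(h)=LF_\alpha C_\pm F_\Theta B_\pm$ with
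\begin{align*}
C_\pm&=e^{\bar\alpha\mu\sigma}\,G_3(h_*)(I+Z_\pm(h_*))^{-1}\,e^{-\bar\alpha\mu\sigma},\\
B_\pm&=e^{(\bar\alpha+\bar\Theta)\mu\sigma}\,e^{\sigma\int d\,dh}\,(I+Z_\pm(h))\,G_3(h)^{-1}.
\end{align*}
Condition (ii) of Lemma~\ref{rh} holds for large $N$, uniformly in $h$. Condition (iii) holds because both products are formed from the same solution of \eqref{reduced}. Hence $|\pi\Sym\Phi_N(h)|=|\pi\Sym\Psi(h)|<2$.
\end{proof}

We can now prove the theorems of the introduction.

\medskip\noindent{\it Proof of Theorems~\ref{main} and \ref{assoc}.}
Take $k\ge2$, and take $S=\{0\}$ if no set is given. For any frame write $\epsilon=|\pi x-f|$. Start with $v=e_1$ and $\eta=zE_-$, where $z$ is a coordinate vanishing at the base point. Choose the initial value, and a disk $D_0$ so small, that $\epsilon<1$ on $D_0$. Exhaust $M$ by admissible domains $D_0,D_1,\dots$ with real analytic boundary, each in the interior of the next. We construct global frames on $D_n$, $n\ge1$, each approximating the previous one on $D_{n-1}$, such that
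\begin{equation}\label{induction}
\epsilon<10\ \text{ on } D_n,\qquad |x-(f,n)|<1\ \text{ on }\partial D_n .
\end{equation}
Every approximation is taken so close that all strict inequalities already obtained on compact sets persist.

Suppose the frame on $D_n$ is given. Triangulate $D_{n+1}$ with $D_n$ as a subcomplex, so finely that $f$ oscillates by less than $1$ on each triangle outside $D_n$. Since $D_n$ is admissible, each of these triangles can be joined to $\partial D_{n+1}$ across sides not in $D_n$. They can therefore be removed one at a time, each through a free side, until only $D_n$ and a graph remain. In the reverse order, $D_{n+1}$ is built from $D_n$ by first adding edges, and then adding triangles which meet the preceding set in exactly two sides. All the intermediate sets are admissible.

We add the edges by Lemma~\ref{edge}, with $\epsilon<1$ along them. When an edge closes a loop for the first time in the whole construction, we make its monodromy close to $m_*$. Now $\epsilon<1$ at every vertex outside the interior of $D_n$.

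We add the triangles so that $\epsilon<4$ on their sides and $\epsilon<7$ on the triangles themselves. Let $\Delta$ be the next one, and $K$ the set built so far. Choose the neighborhood $D$ of $K$ so thin that $\epsilon<4$ on $D\cap\Delta$, and $\epsilon<1$ where $D$ meets the new side of $\Delta$. The latter is possible because this happens only near two vertices. Choose $P$ with $\pi P\in f(\Delta)$, and apply Lemma~\ref{steer} on $D$ with $c=P$ and small $\ve<\ve_1$. Afterwards $\epsilon<7$ on $D\cap\Delta$, and $\epsilon<4$ where $D$ meets the new side. Now apply Lemma~\ref{cylinder}. Its first alternative preserves these bounds, and its second gives $\epsilon<3$.

When all triangles have been added, $\epsilon<7$ on $D_{n+1}$ outside the interior of $D_n$. Lemma~\ref{steer} on $D_{n+1}$, with $c=(f,n+1)$, gives \eqref{induction} for $n+1$.

If the approximations improve fast enough, the maps $F$ converge smoothly on compact sets. The limit satisfies \eqref{mc} with $a$ nilpotent and nowhere zero, and its monodromies lie in $\G$. It gives a conformal immersion $x\colon M\to\R^3$ of mean curvature one with $|\pi x-f|\le10$. Moreover $|x_3-n|\le1$ on $\partial D_n$. A divergent path crosses $\partial D_n$ for all large $n$ and so has infinite length; thus $x$ is complete. This proves Theorem~\ref{main}.

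If $M$ is not simply-connected, some edge did close a loop, and its monodromy has stayed close to $m_*$. Lemma~\ref{periods} gives the statements about force, torque and associates. Since $x$ is not totally umbilic, the count of immersions follows from \cite[Lemma 3.1]{st}.
\hfill$\Box$\medskip

\begin{remark}{\rm
The integer $k$ is arbitrary, and the motions \eqref{period} are the identity up to $O(t^{2k-1})$. Force and torque are the first two Taylor coefficients of these periods. So no finite number of further coefficients can be a sufficient condition for the associate deformation to exist.}
\end{remark}

\begin{remark}\label{sharp}{\rm
On a surface of mean curvature one the Laplacian of $|\pi x|^2$ is at least $2-4|\pi x|$. Since $\C$ has no bounded strictly subharmonic function, for $M=\C$ and $f=0$ the constant in Theorem~\ref{main} cannot be less than $\frac12$.}
\end{remark}

\section{Applications}

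The construction may start from a given surface, and this yields a Runge theorem.

\begin{theorem}\label{approx}
Let $K$ be a connected, smoothly bounded compact domain in an open Riemann surface $M$, such that no component of $M\setminus K$ is relatively compact. Let $x^0$ be a conformal immersion with constant mean curvature $H\ne0$, defined near $K$, with an isolated umbilic in the interior of $K$. Then $x^0$ is a smooth limit on $K$ of proper conformal immersions $M\to\R^3$ with mean curvature $H$.
\end{theorem}

\begin{proof}
Take $H=1$, $S=\{0\}$ and $k=1$. On a regular neighborhood $U$ of $K$ define the $(1,0)$-form $a$ by $dx^0=-i(a+a^*)$, and solve \eqref{mc} so that $\Sym F=x^0$. The monodromies of $F$ lie in $\G$, because $x^0$ is single-valued. The $(0,1)$-part of \eqref{mc} is positive and defines a holomorphic principal $\Lambda^+$-bundle on $U$. This bundle is trivial by Bungart's theorem \cite{bu}, so there is a single-valued $B\colon U\to\Lambda^+$ with $FB$ holomorphic (compare \cite{dpw,dh}).

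The coefficient of $\la^{-1}$ in the potential is nilpotent and nowhere zero. It can be written as $\nu(v)\theta$ with $v$ single-valued, once $\theta$ is multiplied by a zero-free holomorphic function on $M$ with suitable winding numbers. Such a function exists because $H^1(M,\Z)\to H^1(U,\Z)$ is onto. By \eqref{regauge} we have a frame on $K$. Take $f$ proper and equal to $\pi x^0$ near $K$, and begin the induction of \S~\ref{extension} from a slightly larger domain with real analytic boundary.
\end{proof}

Nadirashvili \cite{na} constructed a complete bounded minimal disk, and minimal examples of every bordered conformal type are given in \cite{adfl}. For $H\neq0$ the analogous result needs no estimates beyond those already made.

\begin{theorem}\label{bounded}
The interior $M$ of any compact bordered Riemann surface has a complete bounded conformal immersion in $\R^3$ with constant mean curvature $H\ne0$. If $M$ is not a disk, the conclusions of Theorem~\ref{assoc} can be required as well.
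\end{theorem}

\begin{proof}
Regard $\overline M$ as the domain $D_1$ in a slightly larger open Riemann surface. The first step of \S~\ref{extension} gives a frame on $\overline M$. Apply Lemma~\ref{steer} to $\overline M$ repeatedly, with the constant maps $c_n=(0,0,(-1)^n)$. After the $n$-th step choose a compact domain $K_n\subset M$, so that these exhaust $M$ and $|x-c_n|<\frac12$ on $\overline M$ outside the interior of $K_n$. Make all later approximations on $K_n$. The next step gives $|x|<5$ outside $K_n$, so the limit is bounded. It is complete because $|x-c_n|\le\frac12$ on $\partial K_n$ for every $n$. Lemma~\ref{periods} applies as before.
\end{proof}

Finally, prescribing a second associate has a consequence in the three-sphere.

\begin{corollary}
Every open Riemann surface has a complete conformal minimal immersion in $\mathbb S^3$.
\end{corollary}

\begin{proof}
Carry out the construction of \S~\ref{extension} with $e^{iS}=\{1,-1\}$. The value of $F$ at $\la=-1$ is then a single-valued map $M\to SU(2)=\mathbb S^3$ with Maurer--Cartan form $2(a^*-a)$. It is conformal, its metric is a constant multiple of that of $x$, and it is harmonic because $d(a+a^*)=0$.
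\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ach} A. Alarc\'on, I. Castro-Infantes and J. Hidalgo. Complete CMC-1 surfaces in hyperbolic space with arbitrary complex structure. arXiv preprint, 2023.
\bibitem{adfl} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez. Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves. {\it Proc. London Math. Soc.} 111 (2015).
\bibitem{af} A. Alarc\'on and F. Forstneri\v c. Null curves and directed immersions of open Riemann surfaces. {\it Invent. Math.} 196 (2014).
\bibitem{af2} A. Alarc\'on and F. Forstneri\v c. Families of proper minimal surfaces. arXiv:2605.19883.
\bibitem{afl} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez. {\it Minimal Surfaces from a Complex Analytic Viewpoint}. Springer, 2021.
\bibitem{al} A. Alarc\'on and F. J. L\'opez. Minimal surfaces in $\R^3$ properly projecting into $\R^2$. {\it J. Differential Geom.} 90 (2012).
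\bibitem{bc} R. Beals and R. R. Coifman. Scattering and inverse scattering for first order systems. {\it Comm. Pure Appl. Math.} 37 (1984).
\bibitem{bis} E. Bishop. Subalgebras of functions on a Riemann surface. {\it Pacific J. Math.} 8 (1958).
\bibitem{bi} A. Bobenko and A. Its. The Painlev\'e III equation and the Iwasawa decomposition. {\it Manuscripta Math.} 87 (1995).
\bibitem{bu} L. Bungart. On analytic fiber bundles I. {\it Topology} 7 (1968).
\bibitem{dh} J. Dorfmeister and G. Haak. Construction of non-simply connected CMC surfaces via dressing. {\it J. Math. Soc. Japan} 55 (2003).
\bibitem{dpw} J. Dorfmeister, F. Pedit and H. Wu. Weierstrass type representation of harmonic maps into symmetric spaces. {\it Comm. Anal. Geom.} 6 (1998).
\bibitem{gr} L. M. Graves. Some mapping theorems. {\it Duke Math. J.} 17 (1950).
\bibitem{ka} N. Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. {\it Ann. of Math.} 131 (1990).
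\bibitem{kkrs} M. Kilian, S.-P. Kobayashi, W. Rossman and N. Schmitt. Constant mean curvature surfaces of any positive genus. {\it J. London Math. Soc.} 72 (2005).
\bibitem{mt} W. H. Meeks III and G. Tinaglia. The rigidity of embedded constant mean curvature surfaces. {\it J. Reine Angew. Math.} 660 (2011); arXiv:0801.3409.
\bibitem{na} N. Nadirashvili. Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces. {\it Invent. Math.} 126 (1996).
\bibitem{ps} A. Pressley and G. Segal. {\it Loop Groups}. Oxford University Press, 1986.
\bibitem{st} B. Smyth and G. Tinaglia. The number of constant mean curvature isometric immersions of a surface. {\it Comment. Math. Helv.} 88 (2013). Statement numbers refer to the arXiv version.
\bibitem{tr} M. Traizet. Construction of constant mean curvature $n$-noids using the DPW method. {\it J. Reine Angew. Math.} 763 (2020).
\end{thebibliography}

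\end{document}
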